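\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathcal M}
\newcommand{\step}[1]{\medskip\noindent\textit{#1.}}

\title{Bi-Lipschitz parametrization of nonpositively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Busemann space which is a topological manifold of dimension $n\le4$ is bi-Lipschitz homeomorphic to $\R^n$ if and only if it is doubling, with distortion controlled by the doubling constant.
This fails for CAT($0$) manifolds in every dimension $n\ge5$, but we show that it holds for Hadamard manifolds of all dimensions.
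It follows that topological manifolds of dimension at most four with curvature bounded above have bi-Lipschitz charts at every point, and that the stability theorem of Lytchak--Nagano holds in the Lipschitz category.
The proof is based on the asymmetric strainers of Fujioka--Gu.
\end{abstract}

\maketitle

\section{Introduction}

A complete geodesic space is a \textit{Busemann space} if the distance between any two constant-speed geodesics is a convex function of the parameter.
Examples are Hadamard manifolds, CAT($0$) spaces, and strictly convex Banach spaces.
Gromov \cite{Gr} asked whether a topological manifold with such a metric must be homeomorphic to Euclidean space.
The answer is no in dimensions $\ge5$ \cite{DJ} and yes in dimensions $\le4$.
Dimension four was settled by Lytchak--Nagano--Stadler \cite{LNS} for CAT($0$) metrics and by Fujioka--Gu \cite{FG} in general.

This paper treats the metric form of the question: when is a nonpositively curved manifold \textit{bi-Lipschitz} to Euclidean space?
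This is the nonpositively curved case of the bi-Lipschitz parametrization problem \cite{Se,He}.
Without a curvature bound, even Ahlfors regularity and linear local contractibility do not suffice, as shown by Semmes \cite{Se} in dimension three and by Laakso \cite{La} in dimension two.

\subsection{Main results}

We call a subset $U$ of a metric space \textit{$N$-doubling} if every ball contained in $U$ is covered by $N$ balls of half the radius.

\begin{thm}\label{thm:main}
For all $n$ and $N$ there is $L=L(n,N)$ with the following property.
Let $X$ be either
\begin{itemize}
\item[(T)] a Busemann space that is a topological $n$-manifold, where $n\le4$, or
\item[(S)] a Hadamard manifold of any dimension $n$.
\end{itemize}
If $B(x,R)$ is $N$-doubling, then $B(x,R/L)$ has an $L$-bi-Lipschitz embedding into $\R^n$.
If $X$ is $N$-doubling, then it is $L$-bi-Lipschitz homeomorphic to $\R^n$.
\end{thm}

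The doubling condition is clearly necessary.
Locally it is automatic, which leads to the next statement.

\begin{thm}\label{thm:loc}
Let $X$ be a topological manifold of dimension $n\le4$.
Suppose its metric has curvature bounded above, or is complete, geodesic and locally Busemann.
Then every point has a neighborhood bi-Lipschitz homeomorphic to an open subset of $\R^n$.
\end{thm}

\subsection{Comments}

Both theorems fail for singular metrics in each dimension $n\ge5$.
Let $H$ be the Poincar\'e homology sphere, scaled to be CAT($1$).
Then $\R^{n-4}\times C(H)$ is a doubling CAT($0$) space, homeomorphic to $\R^n$ by the double suspension theorem \cite{Ca}.
It has no bi-Lipschitz chart along $\R^{n-4}$, since a closed set of Hausdorff dimension $n-4$ cannot create fundamental group in a Euclidean ball \cite{SS}.

For CAT($0$) surfaces, Theorem \ref{thm:main} follows from work of Fu \cite{Fu} and Bonk--Lang \cite{BL}.
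In higher dimensions, the known charts require the space to be almost regular.
They exist off a closed set of codimension two in CAT($\kappa$) manifolds \cite{LN1,LNS}, and on an open dense set in Busemann manifolds \cite[Theorem 5.30]{FG}; see \cite{F} for further structure theory.
Globally, Nagano \cite{Na} recently proved that an $n$-dimensional geodesically complete CAT($0$) space is bi-Lipschitz to $\R^n$ if its Tits boundary is close to the round $(n-1)$-sphere.
Our results make no smallness assumption.
As far as we know, Theorem \ref{thm:loc} was open even for CAT($0$) $3$-manifolds.

\subsection{Applications}

\begin{cor}\label{cor:vol}
Suppose a Hadamard $n$-manifold satisfies $\operatorname{vol}B(x,r)\le\theta r^n$ for some $x$ and all $r$.
Then it is $L(n,\theta)$-bi-Lipschitz homeomorphic to $\R^n$.
\end{cor}

\begin{thm}\label{thm:stab}
Let compact $n$-manifolds $X_j$ converge to a compact space $X$ in the Gromov--Hausdorff topology.
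Suppose that, for fixed $r>0$ and $\kappa$, either
\begin{enumerate}
\item $n\le4$, each $X_j$ is a locally Busemann geodesic space, and its universal covering map is injective on $r$-balls; or
\item each $X_j$ is Riemannian with $\sec\le\kappa$ and injectivity radius $\ge r$.
\end{enumerate}
Then $X$ is a Lipschitz manifold.
For some $L$ and all large $j$ there are $L$-bi-Lipschitz homeomorphisms $X\to X_j$ that are $o(1)$-approximations.
\end{thm}

In case (2), homeomorphisms were obtained by Lytchak--Nagano \cite[Theorem 1.3]{LN2}.
Uniformly Lipschitz homotopy equivalences for CAT spaces are given in \cite{FMY}.
Perelman announced a similar statement for lower curvature bounds (see \cite{Ka}); we do not use it.

\subsection{Main tool}

The idea we take from \cite{FG} is that strainers can be built without angles.
Monotonicity of the geodesic contraction controls branching, and convexity controls the old coordinates along geodesics to a new point.
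The result is only a triangular system, and its first coordinate is even allowed to have branching geodesics.

In \cite{FG} these two monotonicities are applied at one point and at small scales, and they give homotopy information.
Here we use them to put a partial order on all rescaled limits of strainer maps.
If uniform charts fail to exist, there is a maximal counterexample, and it is a cone.
Away from its vertex the strainer extends, so reverse induction on the rank provides charts.
We glue these over all scales at which a nearby manifold resembles the cone, forming a \textit{neck}.
Where the resemblance stops, maximality provides charts on the remaining \textit{core}.
Lipschitz structures are not unique in dimension four \cite{DS}, and it is the branching first coordinate that shows $4$-dimensional cores to be standard.

Several other ideas are borrowed.
Reverse induction with gluing goes back to Perelman \cite{Ka}, and the neck is modeled on \cite{CJN}.
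The Lipschitz topology follows Sullivan \cite{Su} and Tukia--V\"ais\"al\"a \cite{TV}.

\step{Organization}
Section \ref{sec:pre} recalls strainers, and Section \ref{sec:lip} supplies the Lipschitz topology.
Section \ref{sec:key} introduces the maximal counterexample.
Necks and cores are treated in Sections \ref{sec:neck} and \ref{sec:core}.
Section \ref{sec:prf} completes the proofs, and Section \ref{sec:prob} lists two problems.

\section{Preliminaries}\label{sec:pre}

In this section we fix terminology and state the results of \cite{FG} that we need.

\subsection{Notation}

Products carry the maximum metric, and $C$ denotes various constants.
A \textit{Lipschitz manifold} is a metric space locally bi-Lipschitz to open subsets of $\R^d$.
Homeomorphic Lipschitz manifolds of dimension $\le3$ are locally bi-Lipschitz homeomorphic \cite{Su,TV}.

A \textit{cone} is a proper pointed space $(F,o)$ with an action $c\mapsto tc$ of $(0,\infty)$ fixing $o$ such that
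\[d(tc,tc')=t\,d(c,c'),\qquad d(sc,tc)=|s-t||c|,\qquad\text{where }|c|:=d(o,c).\]
We write $F(t)=\{|c|\le t\}$ and call $\{|c|=1\}$ the \textit{link}.
A cone is bi-Lipschitz to the Euclidean cone over its link.

\subsection{Busemann manifolds}

Fix $n$, $N$, and one of the cases (T), (S).
Let $X$ be a manifold of that type.
It is proper, its geodesics extend, and each of its balls is doubling \cite[Propositions 3.1, 3.6]{FG}.
Let $\lambda^z_t(y)$ be the point at fraction $t$ of the geodesic from $z$ to $y$.
For $0<t\le1$ the map $\lambda^z_t:X\to X$ is onto, and
\begin{equation}\label{eq:conv}
d(\lambda^z_ty,\lambda^{z'}_ty')\le t\,d(y,y')+(1-t)\,d(z,z').
\end{equation}

\subsection{Strainers}

For a convex function $\phi$, let $D_y\phi(q)$ be its derivative at $y$ along the unit-speed geodesic toward $q$.

\begin{dfn}\label{dfn:str}
A map $f=(f_1,\dots,f_k)$ with $f_i=d(p_i,\cdot)$ is a \textit{strainer map of rank $k\ge0$} on an open set $U$ if there are points $\bar p_j$, with $p_j,\bar p_j\notin U$, such that for all $y\in U$, all $j$, and all $i<j$,
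\[D_yf_j(\bar p_j)>\cos\delta,\qquad|D_yf_i(p_j)|<\sin\delta,\qquad|D_yf_i(\bar p_j)|<\sin\delta.\]
In case (T) we omit $\bar p_1$ and the first inequality for $j=1$.
\end{dfn}

In the language of \cite{FG}, this is a $(k,\delta)$-strainer in case (S), and an extended $(k-1,\delta)$-strainer with base point $p_1$ in case (T).
We fix $\delta=\delta(n)$ small enough for the three statements below.

\begin{prop}[Fujioka--Gu]\label{prop:fg}
There is $C_0=C_0(n)$ such that the following holds for a strainer map $f$ on $B(x,C_0s)$ and its fiber $\Pi$ through $x$.
\begin{enumerate}
\item We have $k\le n$ and $f(B(x,s))\supset B(f(x),s/C_0)$, and $\Pi\cap B(x,s)$ is a topological $(n-k)$-manifold.
\item In case (T) with $k\ge1$, write $f=(h,f')$ and $K=\{f'=f'(x),\ h\le h(x)\}$.
Then $K\cap B(x,s)$ is an ANR homology manifold with boundary $\Pi\cap B(x,s)$, and it is contractible in $K\cap B(x,C_0s)$.
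There is a continuous map $\Phi:B(x,s)\to\{f'=f'(x)\}$ with
\[d(\Phi y,y)\le C_0|f'(y)-f'(x)|,\qquad|h(\Phi y)-h(y)|\le\tfrac1{2n}|f'(y)-f'(x)|.\]
\item In case (T) with $n=4$, all metric spheres are homeomorphic to $S^3$.
\end{enumerate}
\end{prop}

In \cite{FG}, openness is Proposition 5.17 and Remark 6.11.
Part (2) consists of Propositions 5.19 and 7.7, Remark 5.22, Claim 6.15 and Corollary 6.17, and part (3) is Corollary 7.9.
The fiber $\Pi$ is smooth in case (S).
In case (T) with $k\ge1$ it is a metric sphere or a homology manifold of dimension $\le2$, hence a manifold.

\begin{lem}\label{lem:acyc}
In case (T) with $k\ge1$ there is $C_1=C_1(n)$ with the following property.
If $f$ is a strainer map on $B(x,C_1s)$, then $\Pi\cap B(x,s)\to\Pi\cap B(x,C_1s)$ is zero on reduced $\mathbb Z_2$-homology.
\end{lem}

\begin{proof}
Put $K_t=K\cap B(x,t)$ and $\Pi_t=\Pi\cap B(x,t)$, and let $t=C_0s$.
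For $y\in K$ and $0\le\tau\le4t$, move $y$ a distance $\tau$ toward $p_1$ and apply $\Phi$.
The resulting point $G(y,\tau)$ satisfies
\[h(G(y,\tau))\le h(y)-\tau/2,\qquad d(G(y,\tau),y)\le C\tau.\]
So $G$ is a homotopy in $K$ from the inclusion to a map that misses $K_t$.
For some $C'$, all tracks meeting $K_t$ start in a compact subset of $K_{C't}$.
Hence $H^*_c(K_t)\to H^*_c(K_{C't})$ vanishes.
By Poincar\'e--Lefschetz duality, so does $H_*(K_t,\Pi_t)\to H_*(K_{C't},\Pi_{C't})$.
A reduced cycle in $\Pi_s$ bounds in $K_t$, so it is the boundary of a class in $H_*(K_t,\Pi_t)$.
It therefore bounds in $\Pi_{C't}$.
\end{proof}

\begin{lem}\label{lem:smooth}
In case (S), let $f$ be a strainer map on a ball containing distinct points $s,y$ with $f(s)=f(y)$.
Then $\nabla f_1,\dots,\nabla f_k,\nabla d(s,\cdot)$ are linearly independent at $y$.
\end{lem}

\begin{proof}
Along the geodesic $sy$, the derivatives of $f_i$ and of $d(\bar p_i,\cdot)$ are nondecreasing, and their sum is at most $\delta$ in absolute value.
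So the derivative of $f_i$ varies by at most $2\delta$, and it vanishes somewhere.
Thus the $k+1$ unit vectors are almost orthogonal.
\end{proof}

\section{Lipschitz topology}\label{sec:lip}

This section contains no curvature.
We prove a filling lemma, an extension lemma, and a gluing statement.
On any cone, $\mu$ denotes the radial homeomorphism that is the identity for $|c|\le4$, equals $c/2$ for $|c|\ge10$, and is affine in $|c|$ in between.

\subsection{Filling}

The following is a form of the infinite repetition argument for the Schoenflies theorem (cf.\ \cite{Ma,GV}).

\begin{lem}\label{lem:fill}
Let $F$ be a cone and $W$ a compact metric space.
Let $\psi:\{3\le|c|\le40\}\to W$ be a bi-Lipschitz embedding such that $\psi(\{|c|>3\})$ is open.
Put $W(t)=W\setminus\psi(\{|c|>t\})$.
Suppose $W$ is a Lipschitz manifold near a point $s$ outside the image of $\psi$, and that
\begin{itemize}
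\item[$(*)$] for every neighborhood $U$ of $s$, some bi-Lipschitz homeomorphism of $W$, equal to the identity near $s$ and outside $W(8)$, takes $W(5)$ into $U$.
\end{itemize}
Then there is a bi-Lipschitz homeomorphism $\Psi:F(40)\to W$ with $\Psi=\psi$ for $|c|\ge8$.
\end{lem}

\begin{proof}
Identify a small neighborhood of $s$ with $B(0,2)\subset\R^d$, where $s=0$.
Let $J_1=\psi\mu\psi^{-1}$, extended by the identity.
Let $J_2$ be given by $(*)$ for $U=B(0,1)$; it is the identity on some $B(0,\rho)$ with $\rho<1$.
Let $J_3$ be a radial bi-Lipschitz homeomorphism, supported in $B(0,2)$, that is $w\mapsto w/2$ on $B(0,\rho)$ and takes $B(0,1)$ into $B(0,\rho)$.

Then $J=J_3J_2J_1$ maps $W$ onto $W(20)$ and satisfies $J\psi(c)=\psi(c/2)$ for $|c|\ge16$.
It equals $w\mapsto w/2$ on $B(0,\rho)$, and $J^3(W)\subset B(0,\rho)$.
Set $\Psi(o)=s$ and
\begin{equation}\label{eq:per}
\Psi(2^{-i}c)=J^i\psi(c)\qquad(i\ge0,\ 8\le|c|\le40).
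\end{equation}
This is well defined.
It is bijective because the sets $J^i(W\setminus J(W))$ partition $W\setminus\{s\}$.
It is locally bi-Lipschitz away from $o$, and $\Psi(c/2)=\Psi(c)/2$ near $o$.
Hence it is bi-Lipschitz.
\end{proof}

\subsection{Extension}

A map between subsets of $\R^k\times Y$ is \textit{fibered} if it commutes with the projection to $\R^k$.
We write $\|h\|$ for its maximal displacement.
The next lemma is Sullivan's deformation theorem \cite{Su} with both constants and parameters (cf.\ \cite{TV,SS,Al}).
We include a proof of this combination.

\begin{lem}\label{lem:ext}
Let $D\subset O\subset\R^k\times\R^d$ with $D$ compact and $O$ open, and let $L\ge1$.
There are $\varepsilon,C>0$ such that every fibered $L$-bi-Lipschitz embedding $h:O\to\R^{k+d}$ with $\|h\|\le\varepsilon$ agrees on $D$ with a fibered $C$-bi-Lipschitz homeomorphism $h'$ of $\R^{k+d}$ satisfying $\|h'\|\le C\|h\|$.
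\end{lem}

\begin{proof}
Call an embedding \textit{small} if its bi-Lipschitz constant is bounded in terms of the data and its displacement is sufficiently small.
Call a construction $h\mapsto h'$ \textit{canonical} if it preserves smallness, sends the identity to the identity, and is Lipschitz for the supremum distance.
Composition, inversion and conjugation are canonical.
So is pasting embeddings that agree on an overlap, after a slight shrinking of their domains.
Applied in each fiber, a canonical construction preserves small fibered embeddings.

\step{Step 1}
A small embedding $h$ of $\{2<|w|<100\}\subset\R^m$ canonically determines a small embedding of $\{|w|<100\}$ equal to $h$ for $|w|\ge8$.
Indeed, let $J=\frac12\mu^{-1}h\mu h^{-1}$, where $h\mu h^{-1}$ is extended inward by the identity.
Then $Jh(w)=h(w/2)$ for $|w|\ge16$.
The map $J$ is $C\|h\|$-close to $w\mapsto w/2$, and equal to it for $|w|\le3$.
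Use \eqref{eq:per} with $\psi=h$.
Only boundedly many iterates of $J$ matter, so the construction is canonical.

\step{Step 2}
Let $B^a,B^b$ be open unit balls, and let $h:B^b\times\R^a\to\R^{b+a}$ be small and the identity outside $B^b\times B^a$.
We construct canonically a small homeomorphism, supported in $B^b\times2B^a$, that equals $h$ on a fixed neighborhood of $0\times\R^a$.
We may assume $b\ge1$.

By \cite{Su}, there is a closed hyperbolic $b$-manifold $Q$ with a smooth immersion $\iota:Q\setminus\{q\}\to\R^b$; for $b=1$ take a circle.
Identify a small neighborhood of $q$ with $\{|p|<200\}\subset\R^b$.
Normalize $\iota$ so that it maps $Q\setminus\{|p|<1/2\}$ into $\frac12B^b$.
We may also realize $\mathbb H^b$ as a Poincar\'e ball $\beta B^b$, $\beta<1$, in such a way that the covering map followed by $\iota$ is the identity near $0$, and $0$ projects outside the chosen neighborhood of $q$.

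Lift $h$ through $\iota$ to a small embedding of $(Q\setminus\{|p|\le1\})\times\R^a$, and extend it by the identity where $|c|>1$.
Step 1 fills the remaining hole.
This gives a small homeomorphism of $Q\times\R^a$ supported in $Q\times8B^a$.
Lift it to $\mathbb H^b\times\R^a$ close to the identity, and conjugate by
\[\Gamma(p,c)=(p,\omega(p)c),\qquad\omega(p)=\min\{1,\,2-2|p|/\beta\}.\]
On the product of $9B^a$ with the unit hyperbolic ball about $p$, the map $\Gamma/\omega(p)$ is uniformly bi-Lipschitz.
So the conjugate is uniformly locally bi-Lipschitz in the Euclidean metric and moves $(p,c)$ by at most $C\|h\|\omega(p)$.
It extends by the identity to a small homeomorphism of $\R^{b+a}$.
Finally, conjugate by a radial map of $\R^a$ that fixes $\frac32B^a$ and takes $8B^a$ into $2B^a$.

\step{Step 3}
Cover $D$ by a finite complex in $O$ made of cubes of a fine grid, and order its cells by dimension.
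Suppose $h$ is already the identity near the cells preceding $\sigma=\sigma'\times\sigma''$, where $\sigma'\subset\R^k$ and $\sigma''\subset\R^d$.
Take a slightly smaller concentric copy of $\sigma$ and thicken it by a thin normal box.
This gives a box disjoint from the preceding cells, and $h$ is the identity near its sides over the boundary of the smaller copy.

In each fiber of this box apply Step 2, in suitable coordinates with $\R^a$ parallel to $\sigma''$.
The resulting family $h'_u$ is the identity for $u$ near the ends of $\sigma'$.
In the directions of $\R^k$ normal to $\sigma'$, cut it off using the Alexander isotopy
\begin{equation}\label{eq:alex}
h^\tau(w)=\tau h(w/\tau)\quad(0<\tau\le1),\qquad h^0=\mathrm{id}.
\end{equation}
If $h$ is $L$-bi-Lipschitz and supported in the $R$-ball of a cone, then $h^\tau$ is $L$-bi-Lipschitz and is $(1+L)R$-Lipschitz in $\tau$.
We obtain a small fibered homeomorphism $h_\sigma$, supported in the box and equal to $h$ near $\sigma$.
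Replace $h$ by $h_\sigma^{-1}h$ and continue.
The product of all the $h_\sigma$ is the required $h'$.
\end{proof}

\subsection{Gluing}

Let $X$ be a metric space with a map $f:X\to\R^k$, and let $Y$ be a Lipschitz manifold.
An \textit{$L$-patch} is an $L$-bi-Lipschitz map $\phi$ from a ball $B(p_0,\rho)\subset\R^k\times Y$ to $X$ such that $f\phi$ is the projection and
\[\phi(B(p,s))\supset B(\phi(p),s/L)\qquad\text{whenever }d(p,p_0)+s\le\rho.\]
For $M\ge1$, the map $(u,y)\mapsto\phi(u/M,y)$ is an $L$-patch on the corresponding $\rho$-ball, for the map $Mf$ and the metric $\max\{d(x,x'),M|f(x)-f(x')|\}$.
We call this \textit{stretching}.
It makes $\phi$ almost independent of the parameter without changing $L$.

We consider a set $\Omega\subset\R^k\times Y$ and a scale function $\ell$ in two settings:
\begin{itemize}
\item[(i)] $\Omega$ lies in a fixed compact set, and $\ell\equiv1$;
\item[(ii)] $Y=F\setminus\{o\}$ for a cone $F$ whose link is a closed Lipschitz manifold, and $\ell(u,c)=|c|$.
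\end{itemize}
Write $B_\rho(p)=B(p,\rho\ell(p))$.

\begin{prop}\label{prop:glue}
For every $L$ and every small $\rho$ there are $\varepsilon_0,\rho',C>0$, independent of $X$ and $\Omega$, with the following property.
Let $\phi_p$ be an $L$-patch on $B_\rho(p)$ for each $p\in\Omega$.
Suppose $d(\phi_p,\phi_q)\le\varepsilon\ell(p)$ on overlaps, where $\varepsilon\le\varepsilon_0$.
Then there is a map $\psi$ whose restriction to each $B_{\rho'}(p)$, $p\in\Omega$, is a $C$-patch within $C\varepsilon\ell(p)$ of $\phi_p$.
If the patches indexed by a subset $\Omega_0$ agree on overlaps, we may take $\psi=\phi_p$ on $B_{\rho'}(p)$ for $p\in\Omega_0$.
\end{prop}

\begin{proof}
After translation and dilation, each $B_\rho(p)$ lies in the product of $\R^k$ with one of finitely many charts of $Y$.
A maximal separated set gives points $p_\beta\in\Omega$ such that the balls $B_{\rho/4}(p_\beta)$ cover $\Omega$.
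The balls $B_\rho(p_\beta)$ can be colored with $m$ colors, $m$ independent of $\Omega$, so that balls of equal color are disjoint.
Let $U_i(t)$ be the union of the $B_t(p)$, where $p\in\Omega_0$ or $p$ is a $p_\beta$ of color $\le i$.
Put $\gamma=\rho/(10m+10)$.

Suppose $\psi$ has been constructed on $U_i(t)$, is a patch on balls of definite relative radius, and is $C\varepsilon\ell$-close to the given patches.
For $p_\beta$ of color $i+1$, the map $h=\phi_{p_\beta}^{-1}\psi$ is defined on $U_i(t-\gamma)\cap B_{t-\gamma}(p_\beta)$.
It is fibered, close to the inclusion, and bi-Lipschitz at a definite scale, hence bi-Lipschitz.
Lemma \ref{lem:ext} gives $h'$ equal to $h$ on $U_i(t-2\gamma)\cap B_{t-2\gamma}(p_\beta)$.
Its constants are uniform, because these two sets can be separated by unions of cubes from a fixed finite grid.
Keep $\psi$ on $U_i(t-2\gamma)$, and define it as $\phi_{p_\beta}h'$ on $B_{t-2\gamma}(p_\beta)$.
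The inductive hypothesis now holds on $U_{i+1}(t-3\gamma)$.
After $m$ steps we still have $t\ge\rho/2$.
\end{proof}

\section{Key lemmas}\label{sec:key}

In this section we state the fibered version of Theorem \ref{thm:main} and study a maximal counterexample to it.

\subsection{Limits and their order}

Consider triples $A=(X,x,f)$, where $X$ is proper and $f:X\to\R^k$ has $1$-Lipschitz coordinates with $f(x)=0$.
We identify isomorphic triples and fix a metric inducing pointed Gromov--Hausdorff convergence together with convergence of the maps.
Put
\[A(z,t)=\bigl(t^{-1}X,\ z,\ (f-f(z))/t\bigr).\]
We call $A$ a \textit{strained manifold of size $R$} if $X$ is of our fixed type, $B(x,R)$ is $N$-doubling, and $f$ is a strainer map on $B(x,R)$ up to an additive constant.
Set $d=n-k$.
An \textit{$L$-chart} is an $L$-bi-Lipschitz embedding $(f,\pi):B(x,1/L)\to\R^k\times\R^d$.

\begin{thm}\label{thm:fib}
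For each $k$ there is $L$ such that every strained manifold of rank $k$ and size $L$ has an $L$-chart.
\end{thm}

An \textit{approximating sequence} is a convergent sequence of strained manifolds whose sizes tend to infinity.
The set $\M$ of their limits is compact and is invariant under $A\mapsto A(z,t)$.
Call $A\in\M$ \textit{wild} if it has an approximating sequence whose $j$-th term has no $j$-chart, and \textit{tame} otherwise.
Wildness is invariant under rescaling.
Diagonal arguments show that the wild elements form a closed set, and that for tame $A$ there is one $L$ such that every approximating sequence eventually has $L$-charts.
Theorem \ref{thm:fib} says exactly that no element is wild.

Write $(X,x,f)\preceq(X',x',f')$ if there is a surjective $1$-Lipschitz map $\lambda:X\to X'$ that preserves the distance to the base point and satisfies $f'_i\lambda\le f_i$ for all $i$.

\begin{lem}\label{lem:ord}
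The relation $\preceq$ is a closed partial order.
If $A\preceq A'\preceq A$, then every map witnessing $A\preceq A'$ is an isomorphism.
Moreover, $A(z,s)\preceq A(z,t)$ for $t\le s$, if $A$ is a strained manifold or belongs to $\M$.
\end{lem}

\begin{proof}
Closedness follows from the Arzel\`a--Ascoli theorem.
If $\lambda,\lambda'$ witness $A\preceq A'\preceq A$, then $\lambda'\lambda$ is a $1$-Lipschitz surjection of each compact ball about $x$, hence an isometry.
An isometry of a compact space is recurrent, so $f_i\lambda'\lambda\le f_i$ is an equality.
Thus $\lambda$ is an isomorphism.
For strained manifolds the last statement is witnessed by $\lambda^z_{t/s}$, by \eqref{eq:conv} and the convexity of the $f_i$.
It passes to limits.
\end{proof}

\begin{lem}\label{lem:patch}
Let $(Z,z,g)\in\M$ be tame and $\Pi=g^{-1}(0)$.
Then $\Pi$ is a Lipschitz $d$-manifold near $z$.
There are $L,\rho$ such that every approximating sequence eventually admits $L$-patches $\phi_j$ on $B((0,z),\rho)\subset\R^k\times\Pi$, with $\phi_j(0,\cdot)$ converging to the inclusion.
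\end{lem}

\begin{proof}
By invariance of domain, an $L$-chart maps each $s$-ball in its domain over the $s/L$-ball about the image of the center.
Along a subsequence, the charts $(f^j,\pi_j)$, normalized to vanish at the base points, converge to a bi-Lipschitz map $(g,\pi)$ with the same property.
Put $\phi_j(v,y)=(f^j,\pi_j)^{-1}(v,\pi(y))$.
The constants do not depend on the subsequence, and every subsequence contains one of this kind.
\end{proof}

\subsection{The maximal counterexample}

We prove Theorem \ref{thm:fib} by reverse induction on $k$; it is vacuous for $k>n$.
Assume it for rank $k+1$, and suppose it fails for rank $k$.
By compactness and Zorn's lemma there is a wild element $T=(T,o,g)$ that is maximal among the wild elements.
Fix an approximating sequence $A_j=(X_j,x_j,f^j)$ for $T$ such that $A_j$ has no $j$-chart.

For $t\le1$, the triple $T(o,t)$ is wild and dominates $T$, so it is isomorphic to $T$.
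After passing to a subsequence, the maps $\lambda_t^{x_j}$ converge to maps $y\mapsto ty$ of $T$.
By Lemma \ref{lem:ord} these are bijections that multiply both distances and $g$ by $t$.
Thus $T$ is a cone, and so is
\[F:=g^{-1}(0).\]
Let $\Lambda$ be the link of $F$, which may be empty.

The proof of the next lemma is the argument of \cite[Sections 4 and 5.1]{FG}, applied along a sequence of spaces.

\begin{lem}\label{lem:rad}
The triple $T(y,1)$ is tame for every $y\in F\setminus\{o\}$, and $\Lambda$ is a closed Lipschitz $(d-1)$-manifold.
\end{lem}

\begin{proof}
Take any approximating sequence for $T(y,1)$, with base points $y_j$ and maps $f$.
Choose $p_j\to o$.
Along a subsequence, $\lambda^{p_j}_{1/2}$ converges to a map $\lambda$ of $T$.
As above, $\lambda$ is a bijection with $g\lambda=g/2$.
Put $\bar y=\lambda^{-1}(y)$, so that $g(\bar y)=0$, and choose $\bar p_j\to\bar y$.

Let $y'_j\to y$, and extend the geodesic $p_jy'_j$ by its own length to a point $q_j$.
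Since $\lambda$ is injective, $q_j\to\bar y$.
Each $f_i$ is convex on $p_jq_j$, and its values at $p_j,y'_j,q_j$ differ by $o(1)$.
Hence both of its one-sided derivatives at $y'_j$ are $o(1)$.
By \eqref{eq:conv}, the geodesics $y'_jq_j$ and $y'_j\bar p_j$ diverge at rate $o(1)$.
Therefore
\[D_{y'_j}f_i(p_j)\to0,\qquad D_{y'_j}f_i(\bar p_j)\to0,\qquad D_{y'_j}d(p_j,\cdot)(\bar p_j)\to1.\]
As $y'_j\to y$ was arbitrary, $(f,d(p_j,\cdot))$ is a strainer map on a ball of fixed radius about $y_j$ for all large $j$.

After rescaling, the inductive hypothesis gives uniform charts for this map, and these are also charts for $f$.
So $T(y,1)$ is tame.
A limit of these charts is an open bi-Lipschitz embedding near $y$ whose first coordinates are $(g,|\cdot|)$.
This proves the claim about $\Lambda$.
\end{proof}

\section{Necks}\label{sec:neck}

In this section we parametrize the fibers of $A_j$ by $F$ at all scales where $A_j$ resembles $T$.
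We usually drop the index $j$.

Let $\eta>0$ be small.
The symbol $\varkappa$ denotes a quantity bounded, for $j\ge j(\eta)$, by a function of $\eta$ that tends to $0$ with $\eta$.
To prove such a bound it suffices to rule out counterexamples with $\eta\to0$ and $j\to\infty$.

\subsection{The stopping scale}

Call $(z,t)\in\bar B(x,1)\times[0,1]$ \textit{admissible} if $A(z,s)$ is within $\eta$ of $T$ for every positive $s\in[t,1]$.
The admissible pairs form a compact set, which contains $(x,t_j)$ for some positive $t_j\to0$.
Put $V=\{u\in\R^k:|u|\le j^{-1/2}\}$.
For $u\in V$ define
\[\Pi_u=f^{-1}(\eta u),\qquad r(u)=\min\{\,t+|f(z)/\eta-u|:(z,t)\text{ admissible}\,\}.\]
Let $z_u$ be a point attaining the minimum.
The function $r$ is $1$-Lipschitz and at most $t_j+j^{-1/2}$.
The pair $(z_u,r(u))$ is admissible, and $|f(z_u)-\eta u|\le\eta r(u)$.

\begin{lem}\label{lem:iso}
If $(z,t)$ and $(z',t)$ are admissible, $t>0$, and $|f(z)-f(z')|\le3\eta t$, then $d(z,z')\le\varkappa t$.
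\end{lem}

\begin{proof}
Take counterexamples with $\eta\to0$ and $d(z,z')/t$ bounded below.
Put $s=\min\{1,\max\{t,d(z,z')\}\}$.
Both $A(z,s)$ and $A(z',s)$ converge to $T$.
In the first limit, $z'$ subconverges to some $y\in F\setminus\{o\}$.
So $T(y,1)\cong T$ is wild, contrary to Lemma \ref{lem:rad}.
\end{proof}

In particular, $d(z_u,x)\to0$ uniformly on $V$ as $j\to\infty$, and
\begin{equation}\label{eq:cent}
d(z_u,z_{u'})\le\varkappa t\qquad\text{if }\ r(u),\,r(u'),\,|u-u'|\le t\le1.
\end{equation}

Let $a:T(1)\to X$ be the approximations realizing $A_j\to T$, where $T(t)$ is the closed $t$-ball about $o$.
Define $\alpha_u:T(1)\to X$ by
\[\alpha_u(y)=\lambda^{z_u}_{|y|}\bigl(a(y/|y|)\bigr),\qquad\alpha_u(o)=z_u.\]
By \eqref{eq:conv},
\begin{equation}\label{eq:gauge}
d(\alpha_u(y),\alpha_{u'}(y))\le d(z_u,z_{u'}).
\end{equation}

\begin{lem}\label{lem:app}
For positive $t\in[r(u),1]$, the map $\alpha_u$ is a $\varkappa t$-approximation from $T(t)$ to $\bar B(z_u,t)$.
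On $T(t)$ it satisfies $|f\alpha_u-\eta u-g|\le\varkappa t$.
\end{lem}

\begin{proof}
For $y\in T(1)$ we have $d(\alpha_u(y),a(y))\le\varkappa$ and $\alpha_u(ty)=\lambda^{z_u}_t\alpha_u(y)$.
Along counterexamples with $\eta\to0$, both $A(z_u,1)$ and $A(z_u,t)$ converge to $T$.
The maps $\lambda_t^{z_u}$ between them subconverge to a map witnessing $T\preceq T$.
By Lemma \ref{lem:ord} it is an isomorphism, a contradiction.
\end{proof}

\subsection{Parametrizing the neck}

From now on, patches refer to the map $f/\eta$ and the stretched metric.
On each fiber this metric is the original one.
Put
\[\Omega=\{(u,c)\in V\times F:\ r(u)\le|c|\le1/4,\ c\ne o\}.\]

\begin{prop}\label{prop:neck}
There are $C,\rho'$ such that, for small $\eta$ and $j\ge j(\eta)$, there is a map $\psi(u,c)=\psi_u(c)$ with the following properties.
\begin{enumerate}
\item It is a $C$-patch on $B_{\rho'}(p)$ for each $p\in\Omega$.
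\item On $\Omega$ we have $d(\psi_u(c),\alpha_u(c))\le\varkappa|c|$.
\item For $u\in V$, the map $\psi_u$ is $C$-bi-Lipschitz on $\{c:(u,c)\in\Omega\}$.
Its image there contains every $y\in\Pi_u\setminus\{z_u\}$ with $2r(u)\le d(z_u,y)\le1/8$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:patch} to $T(y,1)$ for $y\in\Lambda$.
Finitely many of the resulting balls, with halved radii, cover $\Lambda$.
We obtain $L,\rho$, depending only on $T$, such that each $p=(u,c)\in\Omega$ has an $L$-patch $\phi_p$ on $B_\rho(p)$ with
\[d(\phi_p(u',c'),\alpha_u(c'))\le\varkappa|c|.\]
Indeed, along counterexamples with $\eta\to0$, Lemma \ref{lem:app} shows that $A(z_u,|c|)$ converges to $T$ by means of the maps $y\mapsto\alpha_u(|c|y)$ on $T(2)$.
Lemma \ref{lem:patch} then supplies the patches.
Stretching by $1/\eta$ preserves $L$ and reduces their dependence on $u'$ to $O(\eta|c|)$.

By \eqref{eq:cent} and \eqref{eq:gauge}, these patches are $\varkappa|c|$-close on overlaps.
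Proposition \ref{prop:glue} in setting (ii) gives (1) and (2), with $C$ and $\rho'$ independent of $\eta$.

Let $|c'|\le|c|$.
If $d(c,c')<\rho'|c|$, then (1) gives the bi-Lipschitz estimate.
Otherwise it follows from (2) and Lemma \ref{lem:app}, since $\varkappa\ll\rho'$.
Finally, let $y$ be as in (3) and put $t=d(z_u,y)$.
By Lemma \ref{lem:app}, $y$ is $\varkappa t$-close to $\alpha_u(w)$ for some $w$ with $|g(w)|\le\varkappa t$.
By compactness and homogeneity, $w$ is $\varkappa t$-close to a point $c\in F$ with $|c|=t$.
Thus $y$ is $\varkappa t$-close to $\psi_u(c)$.
The openness condition on patches gives $y=\psi_u(c')$ with $d(c,c')\le\varkappa t$.
\end{proof}

We now fix a small $\eta$.
All later constants may depend on it, but not on $j$.
For $3r(u)\le t\le1/4$, let $W_u(t)$ be the compact set
\[W_u(t)=\psi_u(\{c\ne o:r(u)\le|c|\le t\})\cup\bigl(\Pi_u\cap\bar B(z_u,2r(u))\bigr).\]

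\section{Cores}\label{sec:core}

In this section we extend $\psi_u$ over the rest of the cone.
If $r(u)=0$, we simply send $o$ to $z_u$.
The work is in the case $r(u)>0$.

\subsection{A single core}

\begin{lem}\label{lem:core}
Let $j$ be large and $r=r(u)>0$.
Suppose $W_u(40r)$ is a Lipschitz manifold away from its boundary $\psi_u(\{|c|=40r\})$.
Then there is a bi-Lipschitz homeomorphism $F(40r)\to W_u(40r)$ equal to $\psi_u$ for $|c|\ge8r$.
\end{lem}

\begin{proof}
Rescale so that $r=1$, and write $W(t)=W_u(t)$.
By Proposition \ref{prop:fg}(1) there is $s\in\Pi_u$ within $2C_0\eta$ of $z_u$.
We verify condition $(*)$ of Lemma \ref{lem:fill}.

\step{Case 1: type (S), or type (T) with $k=0$}
Put $b=d(s,\cdot)$.
Near each point of $W(8)\setminus\{s\}$, the function $b$ is the first coordinate of a bi-Lipschitz chart of $\Pi_u$.
In case (S) this is Lemma \ref{lem:smooth}.
In case (T) it is Theorem \ref{thm:fib} for rank one, because $b$ is a strainer map on $X\setminus\{s\}$.

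Let $\varepsilon>0$.
For each point of the compact set $E=\Pi_u\cap\{\varepsilon\le b\le6\}$, such a chart gives a bi-Lipschitz homeomorphism supported in $\{0<b<7\}$.
We choose it to move all points near the given one, and to decrease $b$ at every point that it moves.
A composition of finitely many of these never increases $b$, and decreases it by a definite amount on $E$.
A high iterate takes $W(5)\subset\{b\le6\}$ into $\{b\le\varepsilon\}$.

\step{Case 2: type (T) with $k\ge1$}
Here $d\le3$.
Since $j$ is large, the neck extends to $W(10C_1)$, which retracts onto $W(8)$ along $\psi_u$.
By Lemma \ref{lem:acyc}, the compact manifold $W(8)$ is $\mathbb Z_2$-acyclic.
If $d\le2$, it is therefore a disk.
If $d=3$, its boundary is a $2$-sphere, bicollared in $\Pi_u\cong S^3$, so it is a ball by the Schoenflies theorem \cite{Br}.
Hence its interior is locally bi-Lipschitz homeomorphic to $\R^d$.
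Compactly supported radial maps centered at $s$ give $(*)$.
\end{proof}

\subsection{Uniform fillings}

Let $P\subset V\cap\{r>0\}$.
An \textit{$M$-filling} over $P$ is a family of $M$-bi-Lipschitz homeomorphisms $\Psi_u:F(1/4)\to W_u(1/4)$, $u\in P$, such that $\Psi_u=\psi_u$ for $|c|\ge50r(u)$ and
\[d(\Psi_u(c),\Psi_{u'}(c))\le M|u-u'|\qquad\text{whenever }|u-u'|\le r(u)/M.\]

\begin{lem}\label{lem:local}
Let $u_j\in V$ satisfy $r_j:=r(u_j)>0$ for infinitely many $j$.
Along a subsequence, for some $M$, there are $M$-fillings over $V\cap B(u_j,r_j/M)$.
Moreover, $F$ is a Lipschitz manifold near $o$.
\end{lem}

\begin{proof}
Pass to a subsequence such that $A_j(z_{u_j},r_j)$ converges to some $Z\in\M$.
By Proposition \ref{prop:fg}(1), we may assume that $\Pi_{u_j}$ converges to a fiber $\Pi$ of $Z$.
We may also assume that $c\mapsto\psi_{u_j}(r_jc)$ converges to an embedding $\psi_\infty$ of $\{|c|\ge1\}$ into $\Pi$.
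Define $W(t)\subset\Pi$ from $\psi_\infty$ as before.

\step{Step 1}
We show that $Z(y,1)$ is tame for every $y\in\Pi$.
Choose $y_j\in\Pi_{u_j}$ converging to $y$.
In the original scale $d(y_j,x_j)\to0$, so $A_j(y_j,1)\to T$.
By Lemma \ref{lem:ord},
\[A_j(y_j,1)\preceq A_j(y_j,s)\preceq A_j(y_j,r_j/2)\qquad(r_j/2\le s\le1).\]
The right-hand side converges to $Z(y,1/2)$, which therefore dominates $T$.
If it were wild, it would be isomorphic to $T$ by maximality.
Then all the middle terms would converge to $T$, uniformly in $s$.
So $(y_j,r_j/2)$ would be admissible for large $j$, giving $r(u_j)\le r_j/2$.
This is absurd.

\step{Step 2}
By Lemma \ref{lem:patch}, $\Pi$ is a Lipschitz manifold.
We apply Proposition \ref{prop:glue} in setting (i) to $r_j^{-1}X_j$, with $Y=\Pi$ and the parameter $w=M_0(u-u_j)/r_j$.
Take
\[\Omega=\{0\}\times W(41),\qquad\Omega_0=\{0\}\times\psi_\infty(\{30\le|c|\le41\}).\]
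At points of $\Omega_0$ use the patches $(w,\psi_\infty(c))\mapsto\psi_u(r_jc)$.
Elsewhere use finitely many patches from Lemma \ref{lem:patch}.
Their constants are independent of $M_0$ and $j$.
All of them lie within $C/M_0+o(1)$ of the approximations $\Pi\to r_j^{-1}X_j$.
So Proposition \ref{prop:glue} applies if we fix a large $M_0$ and take $j$ large.

We obtain maps $\chi^j_u:W(40)\to\Pi_u$ for $|u-u_j|\le r_j/C$.
They satisfy $\chi^j_u\psi_\infty(c)=\psi_u(r_jc)$ for $30\le|c|\le40$.
In the rescaled metric they are uniformly Lipschitz in $w$, and they are patches at a definite scale that are close to the approximations.
As in the proof of Proposition \ref{prop:neck}(3), for $u\in V$ they are uniformly bi-Lipschitz homeomorphisms onto $W_u(40r_j)$.

\step{Step 3}
Fix one large index $i$ in the subsequence.
Via $\chi^i_{u_i}$, the set $W_{u_i}(40r_i)$ satisfies the hypothesis of Lemma \ref{lem:core}.
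Transporting its conclusion back gives a bi-Lipschitz homeomorphism $\Theta:F(40)\to W(40)$, equal to $\psi_\infty$ for $|c|\ge30$.
In particular, $F$ is a Lipschitz manifold near $o$.

Now put $\Psi_u(c)=\chi^j_u\Theta(c/r_j)$ for $|c|\le40r_j$, and $\Psi_u=\psi_u$ for $|c|\ge30r_j$.
Both pieces are uniformly bi-Lipschitz.
If $|c|\le30r_j$ and $|c'|\ge40r_j$, the distance between their images is comparable to $|c'|$.
Hence these maps form the required fillings.
\end{proof}

\begin{prop}\label{prop:global}
There is $M'$ such that, for all large $j$, there is an $M'$-filling over $V\cap\{r>0\}$.
\end{prop}

\begin{proof}
Arguing by contradiction with Lemma \ref{lem:local}, we find one $M\ge10$ such that, for large $j$, each $u$ with $r(u)>0$ has an $M$-filling over $V\cap B(u,r(u)/M)$.
Since $r$ is $1$-Lipschitz, we can choose such balls whose concentric quarters cover $V\cap\{r>0\}$, and color them with boundedly many colors so that balls of equal color are disjoint.
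We add one color at a time, shrinking the balls slightly at each step as in Proposition \ref{prop:glue}.

Let $\Psi$ be the filling constructed so far and $\Psi'$ the filling over a new ball.
Where both are defined, $h_u=(\Psi'_u)^{-1}\Psi_u$ is a uniformly bi-Lipschitz homeomorphism of $F$, supported in $F(50r(u))$ and uniformly Lipschitz in $u$.
Let $\tau(u)\in[0,1]$ be a $C/r$-Lipschitz cut-off function on the new ball, equal to $1$ on the shrunken old domain and to $0$ outside the old domain.
Over the new ball use $\Psi'_u\circ h_u^{\tau(u)}$, defined by \eqref{eq:alex}.
This agrees with $\Psi$ on the shrunken old domain.
It is uniformly Lipschitz in $u$, because $h_u^\tau$ is $Cr$-Lipschitz in $\tau$.
The number of steps is bounded, so the final constant is uniform.
\end{proof}

\section{Proofs}\label{sec:prf}

In this section we finish the induction and deduce the results of the introduction.

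\begin{proof}[Proof of Theorem \ref{thm:fib}]
Let $\Psi_u$ be the filling of Proposition \ref{prop:global} if $r(u)>0$.
If $r(u)=0$, let it be $\psi_u$ extended by $\Psi_u(o)=z_u$.
All these maps are uniformly bi-Lipschitz.

\step{Step 1}
We claim that $\Psi_u(c)$ is uniformly Lipschitz in $u\in V$.
Let $\Delta=|u-u'|$.
If $\Delta\le r(u)/M'$, this is part of the definition of a filling.
Otherwise $r(u),r(u')\le C\Delta$.
If in addition $|c|\ge C'\Delta$ for a large constant $C'$, then both points lie in one patch of the neck.
In the remaining case, $\Psi_u(c)$ and $\Psi_{u'}(c)$ are within $C\Delta$ of $z_u$ and $z_{u'}$, and \eqref{eq:cent} applies.

Since $f\Psi_u=\eta u$, it follows that $(u,c)\mapsto\Psi_u(c)$ is a uniformly bi-Lipschitz embedding of $V\times F(1/4)$.
Its image contains $B(x,1/10)\cap f^{-1}(\eta V)$, and hence $B(x,1/j)$ for large $j$.

\step{Step 2}
We claim that $F$ is a Lipschitz $d$-manifold near $o$.
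If $r(0)>0$ for infinitely many $j$, this is Lemma \ref{lem:local}.
Otherwise, for some $j$, the map $\Psi_0$ identifies a neighborhood of $o$ with an open subset of $\Pi_0$.
In case (S) this fiber is smooth.
In case (T) it is a topological manifold, so $\Lambda$ is a homotopy sphere of dimension $\le3$, or is empty if $d=0$.
By the Poincar\'e conjecture and the uniqueness of Lipschitz structures, $\Lambda$ is bi-Lipschitz to the round sphere.
The claim follows.

\step{Step 3}
By dilation, $F(1/4)$ has a bi-Lipschitz embedding into $\R^d$.
Combining this with Step 1, we get a $j$-chart for $A_j$ when $j$ is large.
This contradicts the choice of $A_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first statement is Theorem \ref{thm:fib} for $k=0$, after rescaling.
If $X$ is $N$-doubling, let $R\to\infty$ to get an $L$-bi-Lipschitz embedding $X\to\R^n$.
Its image is closed by completeness and open by invariance of domain.
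\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
In the locally Busemann case, the universal cover is a Busemann space \cite{AB}.
In the CAT($\kappa$) case, each small open ball carries a complete CAT($-1$) metric that is locally bi-Lipschitz to the given one \cite[Theorem 1.1]{LS}.
Either way, we reduce to a manifold of type (T).
Its balls are doubling, so Theorem \ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vol}]
The ratio $\operatorname{vol}B(y,r)/r^n$ is nondecreasing in $r$.
It starts at the Euclidean value and tends to a limit independent of $y$, which is at most $\theta$.
So the manifold is $N(n,\theta)$-doubling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
In case (1), balls of a fixed radius are isometric to balls in the universal cover.
In case (2), rescale so that $\sec\le1$ and the injectivity radius is at least $1$.
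On $B(p,1/2)$ put $\phi=-\log(1/4-d(p,\cdot)^2)$.
Hessian comparison gives $\operatorname{Hess}\phi\ge1$, so multiplying the metric tensor by $e^{2\phi}$ yields a Hadamard manifold.
Near $p$ the two metrics are uniformly bi-Lipschitz.

Since the $X_j$ converge, their packing numbers are uniformly bounded.
By the proof of \cite[Proposition 3.1]{FG}, the balls just described are uniformly doubling, after a fixed reduction of their radius.
Theorem \ref{thm:main} now gives charts of uniform size and distortion at all points of $X_j$.

As in Lemma \ref{lem:patch}, $X$ is a Lipschitz manifold covered by finitely many uniform patches into $X_j$, converging to the inclusions.
Glue them by Proposition \ref{prop:glue} with $k=0$.
The resulting maps are uniformly bi-Lipschitz at a definite scale and are $o(1)$-approximations, so they are uniformly bi-Lipschitz embeddings.
Their images are open and closed, so they are onto.
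\end{proof}

\section{Problems}\label{sec:prob}

Our argument leaves two questions open.
The first concerns singular metrics in the dimensions where the double suspension example exists.

\begin{prob}
Let $X$ be a CAT($\kappa$) manifold of dimension $\ge5$ all of whose iterated spaces of directions are homeomorphic to spheres.
Is $X$ a Lipschitz manifold?
\end{prob}

The second arises because our constants come from compactness.

\begin{prob}
Find an explicit bound for $L(n,N)$ in Theorem \ref{thm:main}.
\end{prob}

\begin{thebibliography}{FMY}
\bibitem[Al]{Al} M. Alattar, Deformations of Lipschitz homeomorphisms, arXiv:2409.06170.
\bibitem[AB]{AB} S. Alexander, R. Bishop, The Hadamard--Cartan theorem in locally convex metric spaces, Enseign. Math. 36 (1990).
\bibitem[BL]{BL} M. Bonk, U. Lang, Bi-Lipschitz parameterization of surfaces, Math. Ann. 327 (2003).
\bibitem[Br]{Br} M. Brown, A proof of the generalized Schoenflies theorem, Bull. Amer. Math. Soc. 66 (1960).
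\bibitem[Ca]{Ca} J. Cannon, Shrinking cell-like decompositions of manifolds. Codimension three, Ann. of Math. 110 (1979).
\bibitem[CJN]{CJN} J. Cheeger, W. Jiang, A. Naber, Rectifiability of singular sets of noncollapsed limit spaces with Ricci curvature bounded below, Ann. of Math. 193 (2021).
\bibitem[DJ]{DJ} M. Davis, T. Januszkiewicz, Hyperbolization of polyhedra, J. Differential Geom. 34 (1991).
\bibitem[DS]{DS} S. Donaldson, D. Sullivan, Quasiconformal 4-manifolds, Acta Math. 163 (1989).
\bibitem[Fu]{Fu} J. Fu, Bi-Lipschitz rough normal coordinates for surfaces with an $L^1$ curvature condition, Indiana Univ. Math. J. 47 (1998).
\bibitem[F]{F} T. Fujioka, Geodesically complete Busemann spaces of nonpositive curvature, arXiv:2612.16269.
\bibitem[FG]{FG} T. Fujioka, S. Gu, Topological regularity of Busemann spaces of nonpositive curvature, arXiv preprint, 2025 (numbering of the revised version).
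\bibitem[FMY]{FMY} T. Fujioka, A. Mitsuishi, T. Yamaguchi, Lipschitz homotopy convergence of Alexandrov spaces II, arXiv:2304.12515.
\bibitem[GV]{GV} D. Gauld, J. V\"ais\"al\"a, Lipschitz and quasiconformal flattening of spheres and cells, Ann. Acad. Sci. Fenn. Ser. A I Math. 4 (1978/79).
\bibitem[Gr]{Gr} M. Gromov, Hyperbolic manifolds, groups and actions, Ann. of Math. Stud. 97 (1981).
\bibitem[He]{He} J. Heinonen, Nonsmooth calculus, Bull. Amer. Math. Soc. 44 (2007).
\bibitem[Ka]{Ka} V. Kapovitch, Perelman's stability theorem, Surv. Differ. Geom. 11 (2007).
\bibitem[La]{La} T. Laakso, Plane with $A_\infty$-weighted metric not bilipschitz embeddable to $\R^n$, Bull. London Math. Soc. 34 (2002).
\bibitem[LN1]{LN1} A. Lytchak, K. Nagano, Geodesically complete spaces with an upper curvature bound, Geom. Funct. Anal. 29 (2019).
\bibitem[LN2]{LN2} A. Lytchak, K. Nagano, Topological regularity of spaces with an upper curvature bound, J. Eur. Math. Soc. 24 (2022).
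\bibitem[LNS]{LNS} A. Lytchak, K. Nagano, S. Stadler, CAT(0) 4-manifolds are Euclidean, Geom. Topol. 28 (2024).
\bibitem[LS]{LS} A. Lytchak, S. Stadler, Improvements of upper curvature bounds, Trans. Amer. Math. Soc. 373 (2020).
\bibitem[Ma]{Ma} B. Mazur, On embeddings of spheres, Bull. Amer. Math. Soc. 65 (1959).
\bibitem[Na]{Na} K. Nagano, Asymptotic geometric regularity of CAT(0) spaces, arXiv:2602.20533.
\bibitem[Se]{Se} S. Semmes, Good metric spaces without good parameterizations, Rev. Mat. Iberoamericana 12 (1996).
\bibitem[SS]{SS} L. Siebenmann, D. Sullivan, On complexes that are Lipschitz manifolds, in Geometric Topology, Academic Press, 1979.
\bibitem[Su]{Su} D. Sullivan, Hyperbolic geometry and homeomorphisms, in Geometric Topology, Academic Press, 1979.
\bibitem[TV]{TV} P. Tukia, J. V\"ais\"al\"a, Lipschitz approximation and quasiconformal extension, Ann. Acad. Sci. Fenn. Ser. A I Math. 6 (1981).
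\end{thebibliography}

\end{document}
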